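\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{enumerate}
\usepackage[unicode]{hyperref}

\renewcommand{\k}{\Bbbk}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\fp}{\mathfrak p}
\newcommand{\oK}{\overline K}
\newcommand{\oX}{\overline X}
\newcommand{\Sk}{\operatorname{Sk}}
\newcommand{\Core}{\operatorname{Core}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ev}{\operatorname{ev}}

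\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{setup}[theorem]{Setup}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[The intersection of all skeleta]{Additive group actions and the intersection of all skeleta of a degeneration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth proper variety over $\k((z))$, with $\k$ algebraically closed of characteristic zero.
The core of $X$ is the set of valuations that lie on the skeleton of every snc model over every finite extension of $\k((z))$.

We prove that a valuation belongs to the core if and only if it is Abhyankar and, for every affine open subset, the associated graded ring has no nonzero homogeneous locally nilpotent derivation.
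In particular, an integral polarized special fibre can be contracted on a polarized snc model, after a finite extension, exactly when it contains a polar cylinder.
We also show that the Matsusaka--Mumford theorem holds with ``not ruled'' weakened to ``without polar cylinders'', and that a surface can have an infinite core and a one-point essential skeleton.
The main tool is the expansion of rational functions into generalized power series.
\end{abstract}

\maketitle

\section{Introduction}

Unless stated otherwise, $\k$ denotes an algebraically closed field of characteristic zero, $R=\k[[z]]$, $K=\k((z))$, and $X$ is a smooth proper geometrically connected $K$-variety of dimension $n\geq1$.
An \emph{snc model} of $X$ is a regular proper model whose special fibre has strict normal crossings support.
Its dual complex embeds into the Berkovich space of $X$ as a set of monomial valuations, called the \emph{skeleton} of the model.
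A curve of positive genus has a minimal snc model and hence a smallest skeleton.
In higher dimension there is usually no minimal snc model, and one wants to know which components of a special fibre, and more generally which points of a skeleton, cannot be avoided by changing the model.

The search for such unavoidable pieces is the starting point of the work of Musta\c t\u a and Nicaise \cite[Section~1.1]{MuNi15}; see also \cite[Section~1]{Nic16}.
We consider the geometric form of the question, in which finite extensions of $K$ are allowed, as they are in semistable reduction.
Put $R_d=\k[[z^{1/d}]]$, $K_d=\Frac R_d$, $\oK=\bigcup_dK_d$, and $\oX=X\otimes_K\oK$.
Let $F$ be the function field of $\oX$.
By a \emph{valuation} we mean a real valuation of $F$ extending $\ord_z$.
For an snc model $\cY$ over $R_d$, let $\Sk(\cY)$ be the set of valuations whose restriction to $K_d(X)$ lies on the skeleton of $\cY$.

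\begin{problem}\label{prob:core}
Describe, without reference to models, the \emph{core}
\[
  \Core(X):=\bigcap_{d\geq1}\ \bigcap_{\cY/R_d}\Sk(\cY).
\]
\end{problem}

There is also a polarized version.
Let $L$ be an ample line bundle on $X$.
An \emph{$L$-model} is an snc model carrying an ample line bundle that restricts to a positive power of $L$.
Intersecting the skeleta of all $L$-models over all $R_d$ gives a set $\Core(X,L)$.

Two sufficient conditions for unavoidability were known.
By Abhyankar's theorem \cite{Abh56}, a component that is not ruled occurs, up to birational equivalence, in every regular proper model.
Musta\c t\u a and Nicaise \cite{MuNi15}, extending a construction of Kontsevich and Soibelman \cite{KoSo06}, used pluricanonical forms to define the \emph{essential skeleton}, which is contained in the skeleton of every snc model over $R$.
Baker and Nicaise computed it for curves \cite{BaNi16}.
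When the canonical class is semiample, it is the skeleton of a minimal dlt model \cite{NiXu16,KNX18}.
Neither condition applies to a ruled component outside the essential skeleton.
To our knowledge, no necessary and sufficient condition was available for $n\geq2$.

Our answer is in terms of locally nilpotent derivations (LNDs), that is, of additive group actions.
For a valuation $v$ and a subring $A\subseteq F$, put
\[
  \gr_vA:=\bigoplus_{\gamma\in\RR}\{f\in A\mid v(f)\geq\gamma\}/\{f\in A\mid v(f)>\gamma\}.
\]
The valuation $v$ is \emph{Abhyankar} if $\gr_vF$ has transcendence degree $n$ over $\gr_v\oK$.
A graded ring is \emph{rigid} if it has no nonzero homogeneous LND.
An open subset of a projective variety is \emph{$L$-polar} if it is the nonvanishing locus of a nonzero section of a positive power of $L$.
The following theorem solves Problem~\ref{prob:core} and its polarized version.

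\begin{theorem}[Description of the core]\label{thm:main}
Let $v$ be a valuation.
\begin{enumerate}[(i)]
  \item One has $v\in\Core(X)$ if and only if $v$ is Abhyankar and $\gr_v\cO(U)$ is rigid for every nonempty affine open subset $U\subseteq\oX$.
  \item One has $v\in\Core(X,L)$ if and only if $v$ is Abhyankar and $\gr_v\cO(U)$ is rigid for every $L$-polar open subset $U\subseteq\oX$.
\end{enumerate}
\end{theorem}

A \emph{cylinder} is a nonempty open subset isomorphic to $Z\times\mathbb A^1$ with $Z$ affine.
Polar cylinders were introduced by Kishimoto, Prokhorov, and Zaidenberg to detect additive group actions on affine cones; see \cite{KPZ13} and the survey \cite{CPPZ21}.
For an integral special fibre, Theorem~\ref{thm:main} gives the following sharp form of Abhyankar's criterion.

\begin{corollary}\label{cor:cylinder}
Let $\cX$ be a flat projective $R$-scheme with an ample line bundle, with generic fibre $(X,L)$ and integral special fibre $(X_0,L_0)$.
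Then $X_0$ contains an $L_0$-polar cylinder if and only if, for some $d$ and some $L$-model $\cY$ over $R_d$, the birational map $\cX\otimes_RR_d\dashrightarrow\cY$ contracts $X_0$.
\end{corollary}

Matsusaka and Mumford \cite{MaMu64} deduced from Abhyankar's criterion that an isomorphism between the generic fibres of two smooth polarized families extends when one special fibre is not ruled.
The same improvement applies here, in every characteristic.

\begin{theorem}[Uniqueness of models]\label{thm:MM}
Let $\cX$ and $\cY$ be flat projective schemes over an arbitrary discrete valuation ring, with ample line bundles $\cL$ and $\cM$ and integral special fibres $X_0$ and $Y_0$.
Assume that $\cY$ is regular and that $X_0$ contains no $\cL|_{X_0}$-polar cylinder defined over the residue field.
Then every isomorphism of the polarized generic fibres extends to an isomorphism $\cX\simeq\cY$.
\end{theorem}

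A variety containing a cylinder is ruled, while even a rational variety need not contain a polar cylinder.
Smooth cubic surfaces with the anticanonical polarization are an example \cite{CPW16}.
Our last result shows that the two known criteria together do not account for the core.

\begin{theorem}[A surface with infinite core]\label{thm:surface}
There is a canonically polarized surface over $\CC((z))$ whose essential skeleton is a single point and whose core contains pairwise distinct valuations $v_\lambda$, $0<\lambda<1$.
For rational $\lambda$, the residue field of $v_\lambda$ is the function field of a rational surface.
\end{theorem}

Other uniqueness theorems for models with uniruled fibres rely on log canonical thresholds \cite{Par01} or on K-stability \cite{BlXu19}.
Graded reductions were brought into non-archimedean geometry by Temkin \cite{Tem04}.
The passage from a derivation to its leading part is a method of Makar-Limanov \cite{ML96}.
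Perepechko proves local nilpotency of such a leading part by comparing orders along the iterates of the derivation, in the setting of curves of automorphisms \cite[Lemma~3.4]{Per26}.
Lemma~\ref{lem:leading}(ii) below is a version of his argument.

The proof of Theorem~\ref{thm:main} runs as follows.
For an Abhyankar valuation $v$, Setup~\ref{setup:series} embeds $F$ into a field of generalized power series, and coefficientwise differentiation shows that every nonzero derivation has a nonzero leading part.
If $v$ misses the skeleton of a model, then some vector field near its centre decreases $v$, by Lemma~\ref{lem:monomial}.
The leading part of this vector field is an LND.
Conversely, an LND makes the graded ring a polynomial ring in one variable $\bar t$ after localization.
In Lemma~\ref{lem:relations} we lift this to a presentation of the ring itself, with relations whose leading terms do not involve $t$.
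We may then divide $t$ by a fractional power of $z$ whose value is slightly less than $v(t)$.
Proposition~\ref{prop:chart} shows that this produces an snc chart on which $v$ is not monomial.
Theorem~\ref{thm:MM} is proved separately, using N\'eron's dilatations in place of vector fields.

\section{Preliminaries}\label{sec:preliminaries}

\subsection{Models and skeleta}

Write $X_d=X\otimes_KK_d$.
Let $\cY$ be an snc model of $X_d$ over $R_d$, and let $\xi$ be the centre on $\cY$ of a valuation $v$.
It lies on the special fibre.
Let $x_0,\ldots,x_r$ be local equations of the components through $\xi$.
Then $v\in\Sk(\cY)$ means that the $x_i$ generate the maximal ideal of $\cO_{\cY,\xi}$ and that
\begin{equation}\label{eq:monomial}
  v(f)=\min\{v(x^\alpha)\mid c_\alpha\neq0\}
\end{equation}
for every $f\in\cO_{\cY,\xi}$ with expansion $\sum c_\alpha x^\alpha$ in $\widehat\cO_{\cY,\xi}\simeq\kappa(\xi)[[x_0,\ldots,x_r]]$.
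The right-hand side does not depend on the coefficient field, and it is unchanged when the $x_i$ are multiplied by units of $\widehat\cO_{\cY,\xi}$ \cite[Section~2.4]{MuNi15}.

We use resolution of singularities in the following form \cite[Section~1.1]{Tem18}.
An integral proper flat $R_d$-scheme with generic fibre $X_d$ becomes an snc model after a sequence of blow-ups.
Their centres can be taken over the set of points at which the scheme is not regular or the special fibre does not have strict normal crossings support.

\begin{lemma}\label{lem:completion}
Let $B\subseteq K_d(X)$ be a finitely generated $R_d$-algebra with $B[1/z]=\cO(U')$ for an affine open subset $U'\subseteq X_d$.
Let $\fp\ni z$ be a prime at which $\Spec B$ is regular and its special fibre has strict normal crossings support.
Then $B_\fp$ is a local ring of some snc model over $R_d$.
If $U'$ is $L$-polar, this can be taken to be an $L$-model.
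\end{lemma}

\begin{proof}
Glue $\Spec B$ and $X_d$ along $U'$.
The result is separated, because the graph of $U'\to X_d$ is closed in $\Spec B\times_{R_d}X_d=U'\times_{K_d}X_d$.
By Nagata's theorem it is open in an integral proper $R_d$-scheme, whose generic fibre is $X_d$ since $X_d$ is proper.
A resolution of this scheme is the required model.

Suppose that $U'$ is the nonvanishing locus of $\sigma\in H^0(X_d,L^m)$, and let $b_i$ be generators of $B$.
After replacing $\sigma$ by a power, $L^m$ is very ample and the $b_i\sigma$ are global sections.
Take a basis $\sigma_j$ of $H^0(X_d,L^m)$ and an integer $e$ with $z^e\sigma_j/\sigma\in B$ for all $j$.
The sections $\sigma$, $b_i\sigma$, $z^e\sigma_j$ embed $X_d$ into a projective space.
In the closure over $R_d$, the chart $\sigma\neq0$ is $\Spec B$.
A resolution of this closure is an $L$-model, since the blow-ups do not change the generic fibre.
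\end{proof}

\subsection{Graded rings}\label{subsec:graded}

When $v$ is fixed, we write $\gr$ for $\gr_v$ and $\bar f\in\gr F$ for the initial form of $f\in F^\times$.
Thus $\gr\oK=\k[\bar z^{\QQ}]$ is the group algebra of $\QQ$.
Initial forms are multiplicative, so $\gr$ commutes with localization:
\begin{equation}\label{eq:localization}
  \gr(A[1/g])=(\gr A)[1/\bar g]\quad\text{for }0\neq g\in A.
\end{equation}
By \eqref{eq:monomial}, every point of a skeleton is Abhyankar.
Indeed, $\gr\cO_{\cY,\xi}=\kappa(\xi)[\bar x_0,\ldots,\bar x_r]$ has transcendence degree $n+1$ over $\k$.

We need the following facts about LNDs of a domain $G$ containing $\QQ$; see \cite[Chapter~1]{Fre17}.
An LND $\partial$ annihilates all units.
If $\partial\neq0$, there is $t\in G$ with $\partial t\neq0$ and $\partial^2t=0$.
For any such $t$, the ring $G[1/\partial t]$ is the polynomial ring in $t$ over the kernel of $\partial$ in $G[1/\partial t]$.
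If $G$ is graded and $\partial$ is homogeneous, $t$ may be chosen homogeneous.
Finally, an affine $\k$-variety admits a nonzero LND if and only if it has a principal open subset that is a cylinder.

\section{The leading part lemma}\label{sec:leading}

\begin{setup}[Series expansion]\label{setup:series}
Let $v$ be Abhyankar.
Choose $g_1,\ldots,g_n\in F^\times$ whose initial forms are algebraically independent over $\gr\oK$.
Then the value of a polynomial in $g_1,\ldots,g_n$ over $\oK$ is the least value of its terms, and $F$ is finite over $\oK(g)$.
In particular, the group $v(F^\times)/\QQ$ is finitely generated, and the residue field of $v$ is finitely generated over $\k$.

Call a subset of $\RR$ \emph{left-finite} if it has finitely many elements below any given bound.
Let $\Omega$ be an algebraic closure of the rational function field $\k(\zeta_1,\ldots,\zeta_n)$.
Let $\Lambda$ be the Levi-Civita field of series
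\[
  f=\sum_{\gamma\in\RR}f_\gamma z^\gamma,\qquad f_\gamma\in\Omega,
\]
whose support $\supp f=\{\gamma\mid f_\gamma\neq0\}$ is left-finite.
It contains $\oK$ and is complete for $\ord_z$.
Its value group is divisible, and its residue field is algebraically closed of characteristic zero, so $\Lambda$ is algebraically closed.

The assignment $g_i\mapsto\zeta_iz^{v(g_i)}$ is an embedding of valued fields $\oK(g)\to\Lambda$.
The extensions of a valuation to an algebraic closure are conjugate, so this extends to an embedding of valued fields
\[
  (F,v)\hookrightarrow(\Lambda,\ord_z).
\]
We identify $F$ with its image.
\end{setup}

\begin{lemma}[Leading part lemma]\label{lem:leading}
Let $v$ be Abhyankar, and let $\delta$ be a nonzero $\oK$-derivation of $F$.
\begin{enumerate}[(i)]
  \item The minimum $e$ of $v(\delta f)-v(f)$ over $f\in F^\times$ exists.
  Hence $\delta$ induces a nonzero homogeneous derivation $\bar\delta$ of $\gr F$ of degree $e$.
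  \item Let $B\subseteq F$ be a subring with $v\geq0$ on $B$ and $\delta(B)\subseteq B$.
  Assume that its $\oK$-span $A$ has fraction field $F$.
  If $e<0$, then $\bar\delta$ restricts to a nonzero LND of $\gr A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Extend $\zeta_i\,\partial/\partial\zeta_i$ to $\Omega$ and apply it coefficientwise.
This gives a $\oK$-derivation $\theta_i$ of $\Lambda$ that does not decrease $\ord_z$.
It satisfies $\theta_ig_i=g_i$ and $\theta_ig_j=0$ for $j\neq i$.
The derivations $\delta$ and $\sum_i(\delta g_i/g_i)\theta_i$ from $F$ to $\Lambda$ agree on $\oK(g)$, and hence on $F$.
This proves (i), with $e=\min_iv(\delta g_i/g_i)$.

In (ii), $\bar\delta$ preserves $\gr A$.
It is nonzero there, because $\gr F$ is a localization of $\gr A$.
Let $0\neq f=\sum_ja_jb_j$ with $a_j\in\oK$ and $b_j\in B$.
Then
\[
  v(\delta^Nf)\geq\min_jv(a_j)\quad\text{for all }N\geq0.
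\]
On the other hand, $\bar\delta^N\bar f\neq0$ implies $v(\delta^Nf)=v(f)+Ne$.
Since $e<0$, this is impossible for large $N$.
\end{proof}

\section{The rigid case}\label{sec:rigid}

We first recognize the points of a skeleton by means of vector fields.

\begin{lemma}\label{lem:monomial}
Let $\cY$ be an snc model over $R_d$, and let $\cO$ be its local ring at the centre of a valuation $v$.
If $v(\delta f)\geq v(f)$ for all $\delta\in\Der_{R_d}(\cO)$ and $f\in\cO$, then $v\in\Sk(\cY)$.
\end{lemma}

\begin{proof}
The values of $v$ on the maximal ideal of $\cO$ have a positive lower bound.
Thus $v$ extends by continuity to $\widehat\cO$, where it may take the value $\infty$.
The module $\Omega^1_{\cO/R_d}$ is finitely presented and $\widehat\cO$ is flat over $\cO$, so
\[
  \Der_{R_d}(\cO,\widehat\cO)=\Der_{R_d}(\cO)\otimes_\cO\widehat\cO.
\]
Therefore no continuous $R_d$-derivation of $\widehat\cO$ decreases $v$.

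Choose a coefficient field $\kappa\supseteq\k$ and write
$\widehat\cO=\kappa[[x_0,\ldots,x_r,y_1,\ldots,y_q]]$, where the $x_i$ define the components of the special fibre.
Units congruent to $1$ have roots of all orders.
After multiplying $x_0$ by a unit, we may thus assume that
\[
  z^{1/d}=\varepsilon x^a,\qquad \varepsilon\in\kappa^\times,\quad a=(a_0,\ldots,a_r),\quad a_i>0.
\]
A continuous $\kappa$-derivation that annihilates $x^a$ is an $R_d$-derivation.
If $q>0$, then $\partial/\partial y_1$ is such a derivation, and it decreases the value of $y_1$.
Hence $q=0$.

For $\lambda\in\QQ^{r+1}$ with $\lambda\cdot a=0$, the derivation $\theta_\lambda=\sum_i\lambda_ix_i\,\partial/\partial x_i$ annihilates $x^a$, so it does not decrease $v$.
Decompose a polynomial $f\in\kappa[x]$ as a sum of joint eigenvectors $f_\chi$ of the $\theta_\lambda$ with distinct eigenvalues.
Each $f_\chi$ is obtained from $f$ by applying a polynomial in the $\theta_\lambda$ with rational coefficients.
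Therefore $v(f_\chi)\geq v(f)$, and $v(f)=\min_\chi v(f_\chi)$.

Two distinct exponents occurring in one $f_\chi$ differ by a nonzero rational multiple of $a$.
As $v(x^a)=1/d\neq0$, the terms of $f_\chi$ have distinct values.
This proves \eqref{eq:monomial} for polynomials, and continuity gives it for power series.
\end{proof}

\begin{proposition}\label{prop:off-skeleton}
Let $\cY$ be an snc model over $R_d$, and let $v\notin\Sk(\cY)$ be an Abhyankar valuation with centre $\xi$.
Then $\xi$ has an open neighbourhood $\cV$ such that $\gr\cO(\cU\otimes_{R_d}\oK)$ is not rigid for any affine open $\cU$ with $\xi\in\cU\subseteq\cV$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:monomial}, some $R_d$-derivation $\delta$ of $\cO_{\cY,\xi}$ decreases the value of some element.
It is regular on a neighbourhood $\cV$ of $\xi$.
Extend $\delta$ to a $\oK$-derivation of $F$ and apply Lemma~\ref{lem:leading}(ii) to $B=\cO(\cU)$.
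\end{proof}

\section{The non-rigid case: a presentation}\label{sec:presentation}

In this section and in Proposition~\ref{prop:chart}, $v$ is Abhyankar and $U\subseteq\oX$ is a nonempty affine open subset such that $\gr\cO(U)$ is not rigid.
We freely replace $U$ by nonempty principal open subsets.
This preserves the property of being $L$-polar.

\begin{setup}[Adapted coordinates]\label{setup:coordinates}
By Subsection~\ref{subsec:graded}, after shrinking $U$ there is $t\in\cO(U)$ such that
\[
  \gr\cO(U)=C[\bar t\,]
\]
is a polynomial ring over a graded subring $C\supseteq\gr\oK$.
Let $M\subseteq\RR$ be the group generated by the degrees occurring in $C$.
The group $M/\QQ$ is finitely generated and torsion-free.
After inverting finitely many functions with initial forms in $C$, we find units $u_1,\ldots,u_s$ of $\cO(U)$ with $\bar u_i^{\pm1}\in C$ whose values give a basis of $M/\QQ$.
Then $C=C_0[\bar z^{\QQ},\bar u^{\pm1}]$, where $C_0$ is the part of degree zero.

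The field $\kappa:=\Frac C_0$ lies in the residue field of $v$, so it is finitely generated over $\k$.
Choose $c_1,\ldots,c_l,b\in\cO(U)$ of value zero, with initial forms in $C_0$, such that $\bar c_1,\ldots,\bar c_l$ is a transcendence basis of $\kappa$ and $\kappa=\k(\bar c)[\bar b]$.
We identify $\k(c)$ with $\k(\bar c)$ and denote by $\mu\in\k(c)[Y_0]$ the minimal polynomial of $\bar b$.
The initial forms of $u$, $c$, $t$ form a transcendence basis of $\gr F$ over $\gr\oK$, whence
\begin{equation}\label{eq:count}
  s+l+1=n.
\end{equation}
We apply Setup~\ref{setup:series} with $g=(u,c,t)$.
Then every product $\varphi z^qu^\alpha t^j$ with $\varphi\in\k(c)^\times$ is a series with exactly one term.

Put
\[
  S:=\oK[u^{\pm1},c],\qquad E:=\Frac S,\qquad A:=\cO(U)\otimes_SE.
\]
Thus $\Spec A$ is a smooth affine curve over $E$, and \eqref{eq:localization} gives
\begin{equation}\label{eq:grA}
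  \gr A=\kappa[\bar z^{\QQ},\bar u^{\pm1}][\bar t\,].
\end{equation}
Let $\widehat E$ be the closure of $E$ in $\Lambda$.
For $m\geq0$, let $w$ be the Gauss valuation on $E[Y_0,\ldots,Y_m,T]$ that extends $v|_E$ and has $w(Y_j)=0$ and $w(T)=v(t)$.
The completion $P_m$ of this ring is an $\widehat E$-affinoid algebra in the sense of \cite{Ber90}.
\end{setup}

The next proof is the subduction algorithm; see, e.g., \cite{KaMa19}.
The series expansion guarantees its convergence, although the value group is dense.

\begin{lemma}\label{lem:subduction}
Every $f\in A$ equals $H(b,t)$ in $\Lambda$ for some $H\in P_0$ with $w(H)\geq v(f)$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the additive monoid generated by $\supp b\subseteq\RR_{\geq0}$.
Both $\Sigma$ and $\supp f+\Sigma$ are left-finite.
Starting with $f_0=f$, we construct elements $f_i\in A$ supported in $\supp f+\Sigma$.

Suppose that $f_i\neq0$, and put $\gamma_i=v(f_i)$.
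By \eqref{eq:grA}, there is a finite sum $H_i$ of terms $\varphi z^qu^\alpha Y_0^aT^j$ with $\varphi\in\k(c)^\times$, each of $w$-value $\gamma_i$, such that
\[
  f_{i+1}:=f_i-H_i(b,t)
\]
has value greater than $\gamma_i$.
Each term of $H_i(b,t)$ is a power of $b$ times a one-term series of order $\gamma_i$.
Its support therefore lies in $\gamma_i+\Sigma\subseteq\supp f+\Sigma$, as required.

The $\gamma_i$ increase strictly within a left-finite set.
Hence either some $f_i$ vanishes or $\gamma_i\to\infty$.
In both cases $H=\sum_iH_i$ has the stated properties.
\end{proof}

\begin{lemma}\label{lem:relations}
There are $y_1,\ldots,y_m\in A$ of positive value with $A=E[b,y_1,\ldots,y_m,t]$, and polynomials $Q_0,\ldots,Q_m\in E[Y_0,\ldots,Y_m,T]$ with $w(Q_j)>0$, such that
\begin{equation}\label{eq:relations}
  \mu(b)=Q_0(b,y,t),\qquad y_j=Q_j(b,y,t)\quad\text{for }1\leq j\leq m.
\end{equation}
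\end{lemma}

\begin{proof}
Take finitely many generators of the $E$-algebra $A$.
By Lemma~\ref{lem:subduction}, we can subtract from each of them a polynomial in $b$ and $t$ so that the differences $y_j$ have positive value.
Let $I\subseteq E[Y_0,\ldots,Y_m,T]$ be the ideal of relations among $b,y,t$.
The Berkovich spectrum $W$ of $P_m/IP_m$ is the affinoid domain
\[
  |b|\leq1,\qquad |y_j|\leq1,\qquad |t|\leq\exp(-v(t))
\]
in the analytification of the smooth curve $\Spec(A\otimes_E\widehat E)$.
The evaluation homomorphism $\ev\colon P_m\to\Lambda$ at $(b,y,t)$ defines a point $\eta\in W$.

We first arrange that $W$ is connected.
Let $W_0$ be the connected component of $\eta$.
Choose $\varepsilon\in P_m$ representing the idempotent that is $0$ on $W_0$ and $1$ on $W\setminus W_0$.
Choose a polynomial $\varepsilon_0$ over $E$ with $w(\varepsilon-\varepsilon_0)>1$, and put
\[
  y_{m+1}:=z^{-1}\varepsilon_0(b,y,t)\in A.
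\]
Then $|y_{m+1}|<1$ on $W_0$ and $|y_{m+1}|>1$ on $W\setminus W_0$.
In particular $v(y_{m+1})>0$, and adding $y_{m+1}$ to the generators replaces $W$ by $W_0$.

An affinoid domain in a smooth curve is regular of pure dimension one; see \cite[Section~2]{Ber93} and \cite{Duc09}.
Since $W$ is now connected, $P_m/IP_m$ is a domain, and its nonzero elements vanish only at points whose residue field is finite over $\widehat E$.
The point $\eta$ is not of this kind, because $\bar t$ is transcendental over $\gr\widehat E=\gr E$.
Therefore
\[
  \ker(\ev)=IP_m.
\]

The elements $\mu(b),y_1,\ldots,y_m$ of $A$ have positive value.
By Lemma~\ref{lem:subduction}, they are the values at $(b,t)$ of series $H_0,\ldots,H_m\in P_0$ with $w(H_j)>0$.
Thus $\mu(Y_0)-H_0$ and $Y_j-H_j$, $j\geq1$, belong to $IP_m$.
The ideal $I$ is dense in $IP_m$.
Sufficiently close approximations in $I$ have the form $\mu(Y_0)-Q_0$ and $Y_j-Q_j$ with $w(Q_j)>0$.
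\end{proof}

\section{The non-rigid case: proof}\label{sec:proof-main}

We use the following classical fact, which goes back to Perron and Zariski; see \cite[Section~4]{KnKu05}.
Given finitely many nonnegative elements of a finitely generated subgroup of $\RR$, this subgroup has a basis of positive elements in which the given elements have nonnegative coordinates.

\begin{proposition}\label{prop:chart}
There are $d\geq1$ and a finitely generated $R_d$-algebra $B\subseteq K_d(X)$ with the following properties.
\begin{enumerate}[(i)]
  \item One has $B[1/z]=\cO(U')$ for an affine open subset $U'\subseteq X_d$, which is $L$-polar if $U$ is.
  \item The valuation $v$ is nonnegative on $B$.
  \item If $\fp$ is the centre of $v$ on $B$, then $B_\fp$ is regular.
  It has a regular system of parameters $x_0,\ldots,x_s,t'$ such that $z^{1/d}$ is a monomial in $x_0,\ldots,x_s$.
\end{enumerate}
\end{proposition}

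\begin{proof}
Take $y_j$ and $Q_j$ from Lemma~\ref{lem:relations}.
The $Q_j$ have finitely many terms.
So the inequalities $w(Q_j)>0$ persist when the weight of $T$ is lowered to a rational number $\tau<v(t)$ close enough to $v(t)$.
Put $t'=z^{-\tau}t$ and $T'=z^{-\tau}T$.
Then $v(t')>0$, and all coefficients of the $Q_j$, regarded as polynomials in $Y_0,\ldots,Y_m,T'$, have positive value.

Choose a nonzero common denominator $h\in S$ such that
\begin{equation}\label{eq:generic-fibre}
  \cO(U)[1/h]=S[1/h,b,y,t']
\end{equation}
and all coefficients of the polynomials $hQ_j$ lie in $S$.
After multiplying $h$ by a unit $z^qu^\alpha$, we have $v(h)=0$.
Let $\Phi\subseteq S$ be the finite set consisting of $h$ and these coefficients.

Choose $d$ so that $\Phi\subseteq K_d[u^{\pm1},c]$, the open set $\{h\neq0\}\subseteq U$ comes from an affine open subset $U'\subseteq X_d$, and the functions $u^{\pm1},c,1/h,b,y,t'$ belong to $\cO(U')$.
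If $U$ is $L$-polar, we can also make $U'$ $L$-polar by enlarging $d$.
By \eqref{eq:generic-fibre} and faithful flatness, the listed functions generate $\cO(U')$ over $K_d$.

Put $\pi=z^{1/d}$, and let $N$ be the multiplicative group generated by $\pi,u_1,\ldots,u_s$.
The valuation $v$ embeds $N$ into $\RR$.
Every term of an element of $\Phi$ has the form $\varepsilon c^\beta\nu$ with $\varepsilon\in R_d^\times$ and $\nu\in N$.
Here $v(\nu)\geq0$ for the terms of $h$, and $v(\nu)>0$ for the terms of the coefficients of the $hQ_j$.
Choose a basis $x_0,\ldots,x_s$ of $N$ with $v(x_i)>0$ in which the following elements have nonnegative exponents: all these $\nu$, the element $\pi$, and the elements $\pi^eu_i^{\pm1}$ for one large $e$.
Then $h\in R_d[x,c]$.
Moreover, $\pi$ and the coefficients of the $hQ_j$ lie in the ideal of $R_d[x,c]$ generated by $x_0,\ldots,x_s$.

Define
\[
  B:=R_d[x,c,1/h,b,y,t'].
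\]
All generators have nonnegative value, which gives (ii).
Since $u_i^{\pm1}\in B[1/z]$, we also have (i).

The local ring $B_\fp$ contains $\k(c)$, and its maximal ideal contains $J:=(x_0,\ldots,x_s,t')$.
By \eqref{eq:relations}, the elements $\mu(b),y_1,\ldots,y_m$ lie in $J$, and so does $\pi$.
Thus $B_\fp/J$ is a nonzero localization of a quotient of
\[
  \k(c)[Y_0,\ldots,Y_m]/(\mu(Y_0),Y_1,\ldots,Y_m)=\kappa.
\]
Hence $J$ is the maximal ideal, and the residue field is $\kappa$.
The dimension formula over $R_d$ and \eqref{eq:count} give
\[
  \dim B_\fp=1+n-l=s+2.
\]
This is the number of generators of $J$, so (iii) holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $v$ is Abhyankar and that $v\notin\Sk(\cY)$ for some snc model $\cY$.
Proposition~\ref{prop:off-skeleton} gives an affine open subset $U=\cU\otimes_{R_d}\oK$ such that $\gr\cO(U)$ is not rigid.
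If $\cY$ is an $L$-model, the nonvanishing loci of sections of powers of its ample line bundle are affine and form a basis of the topology.
Taking $\cU$ among them makes $U$ an $L$-polar subset.
This proves that the conditions in (i) and (ii) are sufficient.

Conversely, let $v$ belong to $\Core(X)$ or to $\Core(X,L)$.
It lies on some skeleton, so it is Abhyankar.
Assume that $\gr\cO(U)$ is not rigid for an affine, respectively $L$-polar, open subset $U$.
By Proposition~\ref{prop:chart} and Lemma~\ref{lem:completion}, there is an snc model, respectively an $L$-model, $\cY$ whose local ring at the centre of $v$ is $B_\fp$.
This centre has codimension $s+2$ and lies on at most $s+1$ components of the special fibre.
Thus $v\notin\Sk(\cY)$, a contradiction.
\end{proof}

\begin{remark}
The Abhyankar condition cannot be omitted: a valuation of type~4 on $\mathbb P^1$ has $\gr F=\gr\oK$, so all its graded rings are rigid.
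Finite extensions are needed as well.
For an elliptic curve of Kodaira type $\mathrm I_0^*$, every snc model over $R$ contains the five components of the minimal one, whereas there is a smooth model over $R_2$.
Over a fixed base, our criterion is therefore sufficient but not necessary.
\end{remark}

\section{Polar cylinders}\label{sec:cylinders}

\begin{proof}[Proof of Corollary~\ref{cor:cylinder}]
The special fibre of $\cX\otimes_RR_d$ is $X_0$ for every $d$.
The valuations $\frac1d\ord_{X_0}$ of the fields $K_d(X)$ are compatible and define an Abhyankar valuation $v$.
The value group of $v$ on $K_d(X)$ is generated by $v(z^{1/d})$.
Hence, on an snc model $\cY$ over $R_d$, the centre of $v$ lies on a single component.
It follows that $v\in\Sk(\cY)$ if and only if $X_0$ is not contracted on $\cY$.

Let $U\subseteq\oX$ be the nonvanishing locus of a nonzero section $\sigma$ of $L^m$.
After multiplication by a scalar, $\sigma$ extends over some $\cX\otimes_RR_d$ with nonzero restriction to $X_0$.
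Let $U_0\subseteq X_0$ be the nonvanishing locus of this restriction.
As $X_0$ is integral,
\[
  \gr\cO(U)=\cO(U_0)[\bar z^{\QQ}].
\]
Every $L_0$-polar subset $U_0$ arises in this way, because sections of high powers of $L_0$ lift to $\cX$.
The homogeneous LNDs of $\cO(U_0)[\bar z^{\QQ}]$ are the LNDs of $\cO(U_0)$ multiplied by powers of $\bar z$.
So this ring is not rigid exactly when some principal open subset of $U_0$ is a cylinder.
Such a subset is again $L_0$-polar, and Theorem~\ref{thm:main}(ii) gives the assertion.
\end{proof}

For Theorem~\ref{thm:MM} we use dilatations, also known as affine modifications; see \cite[Section~3.2]{BLR90} and \cite{KaZa99}.
It is standard that a dilatation along a regular sequence has a cylinder as its exceptional divisor.
The polarization allows us to realize this cylinder as an open subset of $X_0$.

\begin{proof}[Proof of Theorem~\ref{thm:MM}]
In this proof $z$ is a uniformizer of the given discrete valuation ring.
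Identify the polarized generic fibres.
The scheme $\cY$ is regular and connected, hence integral, and $\cX$ is integral by flatness.
Put $v=\ord_{X_0}$, so that $v(z)=1$, and let $\xi\in Y_0$ be the centre of $v$.

Suppose that $\xi$ is the generic point of $Y_0$.
Then the local rings of $\cX$ and $\cY$ at the generic points of the special fibres coincide.
After rescaling the identification of the polarizations by a power of $z$, the stalks of $\cL$ and $\cM$ at these points coincide too.
The special fibres are integral, so a section over the generic fibre extends to either model as soon as it lies in the corresponding stalk.
Thus $(\cX,\cL)$ and $(\cY,\cM)$ have the same section ring, and the isomorphism extends.

Suppose now that $\xi$ has codimension at least two in $\cY$.
We construct a polar cylinder in $X_0$.
Choose a section $\sigma$ of some $\cM^m$, $m>0$, that does not vanish at $\xi$.
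For a suitable integer $j$, the section $z^j\sigma$ extends to a section of $\cL^m$ with nonzero restriction to $X_0$.
Let $\Spec B\subseteq\cY$ and $\Spec A\subseteq\cX$ be the nonvanishing loci of these two sections.
Then $A[1/z]=B[1/z]$, and $A=\{f\in A[1/z]\mid v(f)\geq0\}$ contains $B$.
Put
\[
  B_0:=B,\qquad \fp_i:=B_i\cap zA,\qquad B_{i+1}:=B_i[\fp_i/z]\subseteq A.
\]
If $a\in A$ and $z^ea\in B_i$ with $e>0$, then $z^{e-1}a\in B_{i+1}$.
Since $A$ is finitely generated, $B_i=A$ for large $i$.

We show by induction that $(B_i)_{\fp_i}$ is regular.
For $i=0$ this ring is $\cO_{\cY,\xi}$.
Suppose that it is regular of dimension $r+1$ for some $i$.
Since $v(z)=1$, the element $z$ is not in the square of its maximal ideal.
Hence, for some $g\in B_i\setminus\fp_i$, the ideal $\fp_iB_i[1/g]$ is generated by a regular sequence $z,a_1,\ldots,a_r$.
Then $B':=B_{i+1}[1/g]$ equals $B_i[1/g][T_1,\ldots,T_r]/(zT_j-a_j)$, so
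\begin{equation}\label{eq:dilatation}
  B'/zB'=(B_i/\fp_i)[1/g][T_1,\ldots,T_r].
\end{equation}
As $\fp_{i+1}\cap B_i=\fp_i$, the quotient of $(B_{i+1})_{\fp_{i+1}}$ by $z$ is a localization of a polynomial ring over a field.
Therefore $(B_{i+1})_{\fp_{i+1}}$ is regular.

The height of $\fp_0$ is at least two, and the height of $zA$ is one.
Take the first $i$ for which $\fp_{i+1}$ has height one; then $r\geq1$ in \eqref{eq:dilatation}.
The prime ideal $zB'$ is contained in $\fp_{i+1}B'$, so the two are equal.
This means that $B'\cap zA[1/g]=zB'$.
The rings $B'$ and $A[1/g]$ agree after inverting $z$, and hence $B'=A[1/g]$.
By \eqref{eq:dilatation}, the principal open subset $\{g\neq0\}$ of $\Spec A/zA$ is an $\cL|_{X_0}$-polar cylinder in $X_0$.
This contradicts the hypothesis.
\end{proof}

\section{A surface with infinite core}\label{sec:surface}

We take $\k=\CC$ and use three known results.
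\begin{enumerate}[(a)]
  \item Over an algebraically closed field of characteristic zero, the surface $x_1^2+x_2^3+x_3^5=0$ has no nonzero LND \cite[Lemma~4]{KaZa00}.
  \item For a sufficiently ample linear system on a smooth projective threefold, restriction of line bundles to a very general member, or equivalently to the geometric generic member, is an isomorphism of Picard groups; see \cite{RaSr09}.
  \item A rational map from a regular integral noetherian $\CC$-scheme to a complex abelian variety is a morphism, since the target contains no rational curve \cite[Proposition~6.2]{GLL15}.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:surface}]
Let $J$ be a complex abelian threefold, and let $x_1,x_2,x_3$ be regular parameters at a point $p\in J$.
Let $H$ be a sufficiently ample line bundle.
By Bertini's theorem, there is $f\in H^0(J,H)$ whose zero scheme $X_0$ is smooth away from $p$ and has a local equation congruent to $x_1^2+x_2^3+x_3^5$ modulo $\mathfrak m_p^6$.
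Thus $X_0$ is integral, with one singular point, of type $E_8$.

Take a basis $f_j$ of $H^0(J,H)$.
Choose $a_j\in zR$ algebraically independent over $\CC$ such that $\sum_ja_jf_j(p)$ has order one.
Define
\[
  \cX:=\Bigl\{f+\sum_ja_jf_j=0\Bigr\}\subseteq J\times\Spec R.
\]
This scheme is regular.
Its generic fibre $X$ is a base change of the generic member of $|H|$, so it is a smooth canonically polarized surface.
By (b), every line bundle on $\oX$ comes from $J\otimes\oK$.
Since $J\times\Spec R_d$ is regular, every line bundle on $\oX$ therefore extends to $\cX_d:=\cX\otimes_RR_d$ for some $d$.

We first compute the essential skeleton.
It is the union, over all nonzero pluricanonical forms $\omega$, of the faces of an snc skeleton on which the weight of $\omega$ is minimal \cite{MuNi15}.
Let $\omega$ be $m$-canonical.
After multiplication by a power of $z$, it extends to a section of $\omega_{\cX/R}^{\otimes m}$ whose divisor $D_\omega$ does not contain $X_0$.
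Consider a component $E$ of multiplicity $N_E$ on an snc model dominating $\cX$.
Its weight is
\[
  m+\frac{\ord_E(D_\omega)+m\,a_E}{N_E},
\]
where $a_E$ is the log discrepancy of $E$ for the pair $(\cX,X_0)$.
This pair is purely log terminal, because $X_0$ has Du Val singularities.
So the weight is $m$ at $X_0$ and greater than $m$ at all other components.
The essential skeleton is thus the single point $\ord_{X_0}$.

Next, fix $0<\lambda<1$.
On the local ring of $J\times\Spec R_d$ at $p$, consider the monomial valuation giving the parameters $z^{1/d},x_1,x_2,x_3$ the weights $1/d,\lambda/2,\lambda/3,\lambda/5$.
The equation of $\cX_d$ has initial form $\bar x_1^2+\bar x_2^3+\bar x_3^5$.
Hence the quotient filtration on $\cO_{\cX_d,p}$ has graded ring $\Gamma[\bar z^{1/d}]$, where
\[
  \Gamma:=\CC[\bar x_1,\bar x_2,\bar x_3]/(\bar x_1^2+\bar x_2^3+\bar x_3^5).
\]
This graded ring is a domain, and the filtration is separated by Krull's theorem.
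So the filtration comes from a valuation of $K_d(X)$.
These valuations are compatible as $d$ varies, since the maps between the graded rings are injective.
They define an Abhyankar valuation $v_\lambda$, with $v_\lambda(x_1)=\lambda/2$.

Functions that do not vanish at $p$ have constant initial forms.
By \eqref{eq:localization}, every affine neighbourhood $\cU_0$ of $p$ in $\cX_d$ therefore satisfies
\begin{equation}\label{eq:E8}
  \gr_{v_\lambda}\cO(\cU_0\otimes_{R_d}\oK)=\Gamma[\bar z^{\QQ}].
\end{equation}
For rational $\lambda$, the residue field of $v_\lambda$ is $\Frac\Gamma$, the function field of a rational surface.

Suppose that $v_\lambda\notin\Sk(\cY)$ for an snc model $\cY$ over $R_d$.
By (c), the identity of $X_d$ extends to a morphism $\rho\colon\cY\to\cX_d$.
It sends the centre $\xi$ of $v_\lambda$ to $p$.
Take $\cV$ as in Proposition~\ref{prop:off-skeleton}, an affine neighbourhood $\cU_0$ of $p$, and an affine neighbourhood $\cU\subseteq\cV\cap\rho^{-1}(\cU_0)$ of $\xi$.
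Let $U\subseteq U_0\subseteq\oX$ be the geometric generic fibres of $\cU$ and $\cU_0$.

As $U$ is affine, $\oX\setminus U$ is the support of an effective divisor $D$.
The line bundle $\cO(D)$ extends to $\cX_{d'}$ for some multiple $d'$ of $d$, and the extension is trivial near $p$.
The morphism $\cX_{d'}\to\cX_d$ is finite with a single point over $p$.
We may therefore replace $\cU_0$ by a principal open neighbourhood of $p$, and $\cU$ by its preimage in $\cU$, so that $\cO(D)$ is trivial on $U_0$.
Then $\cO(U)=\cO(U_0)[1/h]$ for some $h\in\cO(U_0)$.

By Proposition~\ref{prop:off-skeleton} and \eqref{eq:E8}, the ring $\Gamma[\bar z^{\QQ}][1/\bar h]$ has a nonzero LND.
It annihilates the units $\bar h$ and $\bar z^q$.
After multiplication by a power of $\bar h$, it restricts to a nonzero LND of $\Gamma[\bar z^{\QQ}]$.
Extending scalars to an algebraic closure of $\Frac\CC[\bar z^{\QQ}]$ contradicts (a).
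Hence $v_\lambda\in\Core(X)$.
\end{proof}

\end{document}
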